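# Dehn twists of finite order, simple singularities, and quantum cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the order of the Dehn twist about an even-dimensional Lagrangian sphere in a closed symplectic manifold, with emphasis on Fano varieties, where finite order does occur. Under assumptions that hold for all monotone manifolds without odd cohomology, we prove that (1) at the level of Floer theory the order is two or infinite, (2) finite order forces the quantum cohomology ring to split off the Milnor algebra of a $D_\mu$-singularity, with $\mu$ constrained by the dimension and the index, and (3) on an even-dimensional Fano complete intersection other than a quadric, every Dehn twist has infinite order.

## 1. Introduction

### 1.1. Context

A Lagrangian sphere $L$ in a $2n$-dimensional symplectic manifold $(X,\omega)$ determines a Dehn twist $\tau_L$, which models the monodromy of a nodal degeneration [Arn95, Sei08]. For odd $n$, the Picard–Lefschetz formula shows that $\tau_L$ has infinite order unless $L$ is rationally null-homologous. For even $n$, the twist has finite order as a smooth mapping class [KR23], so its order in $\pi_0\mathrm{Symp}(X,\omega)$ is a purely symplectic quantity. On closed manifolds, the main known results are the following.

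- The order is two for the vanishing cycle of an even-dimensional quadric [Smi12], and for the standard spheres in monotone del Pezzo surfaces of degree at least five [Sei08].
- Seidel showed that $\tau_L^2$ is non-trivial in many four-manifolds [Sei97, Sei08]. He obtained infinite order for suitable spheres in K3 and Enriques surfaces [Sei00].
- Tonkonog obtained infinite order for vanishing cycles in many divisors of degree at least three, including Fano hypersurfaces [Ton15].
- Li–Li–Wu computed the symplectic Torelli groups of positive rational surfaces [LLW].

These results leave the general problem open.

**Problem 1.1.1.** Which finite orders can $\tau_L$ have, and what does finite order say about $X$?

Our starting point is an idea of Kawamoto [Kaw23], who built on Biran–Membrez [BM16] and Sanda [San21]. If the quantum cohomology ring $QH(X)$ is semi-simple, then $L$ singles out two field factors of $QH(X)$, and $\tau_L$ exchanges them. Kawamoto used these factors to restrict the singularities of degenerations of $X$. We attach a factor of $QH(X)$ to $L$ without assuming semi-simplicity, and show that it controls the iterates of $\tau_L$.

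We make the following assumption throughout.

> $(*)$ The manifold $(X,\omega)$ is closed and connected, of dimension $2n$ with $n\geq 2$ even. No spherical class $B$ has $\omega(B)>0$ and $2-n\leq c_1(B)<0$. An integer $N\geq1$ is given which divides $c_1(X)$ in $H^2(X;\mathbb Z)$, and $H^k(X;\mathbb Q)=0$ for all $k\equiv 1 \pmod{2N}$.

The condition on spherical classes is strong semi-positivity. Assumption $(*)$ holds, with any $N$ dividing $c_1$, for monotone manifolds without odd rational cohomology and for closed four-manifolds with $b_1=0$.

### 1.2. The order of a Dehn twist

Call a symplectomorphism $\psi$ *Floer-trivial* if there are even classes $v\in HF(\psi)$ and $v'\in HF(\psi^{-1})$ with $vv'=v'v=1\in QH(X)$. Multiplication by $v$ then identifies $HF(\psi')$ with $HF(\psi\psi')$ for every $\psi'$.

Floer-trivial maps form a normal subgroup that contains the Hamiltonian diffeomorphisms. We call the order of $\tau_L$ in the quotient group its *Floer order*. Since $b_1(X)=0$, finite order in $\pi_0\mathrm{Symp}(X,\omega)$ implies finite Floer order.

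**Theorem A.** *Assume $(*)$, and let $L\subset X$ be a Lagrangian sphere. The following are equivalent.*

1. *The Floer order of $\tau_L$ is finite.*
2. *The Floer order of $\tau_L$ is two.*
3. *The class $[L]*[L]$ acts non-trivially on $HF(\tau_L^2)$.*

*These conditions hold whenever $[L]$ is not nilpotent in $QH(X)$.*

**Remark 1.2.1.** Theorem A settles the first half of Problem 1.1.1 at the level of Floer theory. We do not prove that a Floer-trivial $\tau_L^2$ is symplectically isotopic to the identity. We also do not treat null-homologous spheres of odd dimension.

### 1.3. Simple singularities in quantum cohomology

For $\mu\geq2$, the Milnor algebra of the $D_\mu$-singularity $x^2y+y^{\mu-1}$ over the Novikov field $\Lambda$ is
$$\mathcal M(D_\mu)=\Lambda[x,y]/\big(xy,\ x^2+(\mu-1)y^{\mu-2}\big).$$
As usual, $D_2=A_1\sqcup A_1$ and $D_3=A_3$. The next result addresses the second half of Problem 1.1.1.

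**Theorem B.** *Assume $(*)$, and suppose that $\tau_L$ has finite Floer order. Then for some $\mu\geq2$ there is a ring isomorphism*
$$QH(X)\cong \mathcal M(D_\mu)\oplus QH'$$
*taking $[L]$ to a non-zero multiple of $(x,0)$. Moreover,*
$$(\mu-1)(n-1)\equiv-1\pmod N. \tag{1.3.1}$$

The case $\mu=2$ is the pair of field factors in [Kaw23]. For $\mu\geq3$ the class $[L]$ is nilpotent. Milnor algebras of simple singularities were found in the quantum cohomology of coadjoint varieties by Perrin–Smirnov [PS], using explicit presentations. In Theorem B they are forced by the monodromy.

### 1.4. Fano varieties

**Theorem C.** *Assume $(*)$. Then $\tau_L$ has infinite order in $\pi_0\mathrm{Symp}(X,\omega)$ in each of the following cases.*

1. *The integers $n-1$ and $N$ are not coprime, and $L$ is arbitrary.*
2. *The algebra $QH(X)/([L])$ is not Frobenius.*
3. *$X$ is a smooth Fano complete intersection other than a quadric or a projective space, with its anti-canonical form, and $L$ is arbitrary.*

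In dimension four, the condition in item 2 is Seidel's obstruction to $\tau_L^2\simeq\mathrm{id}$ [Sei97, Sei08]. So his obstruction excludes every finite order, in every dimension allowed by $(*)$. Item 3 extends [Ton15] from vanishing cycles in Fano hypersurfaces to all Lagrangian spheres in Fano complete intersections.

Theorem B also has an algebro-geometric version, which shows that the nilpotent case occurs.

**Theorem D (Algebraic geometry version).** *Let $V\subset\mathbb P^M$ be a smooth variety of odd dimension $n+1\geq3$ whose dual variety $V^\vee$ is a hypersurface. Suppose that a smooth hyperplane section $X$ has no odd rational cohomology, and that $-K_X=\mathcal O_X(N)$ with $N\geq1$. If a meridian of $V^\vee$ has finite order in $\pi_1(\check{\mathbb P}^M\setminus V^\vee)$, then $QH(X)$ has a factor $\mathcal M(D_\mu)$ satisfying (1.3.1).*

*This applies when $V$ is $\mathrm{Gr}(3,6)$, the $15$-dimensional spinor variety, or $E_7/P_7$. In these cases $\mu\equiv3\pmod N$, and the vanishing cycle has a nilpotent class and a Dehn twist of finite order.*

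Semi-simplicity for hyperplane sections of Grassmannians was studied by other methods in [GLLX].

### 1.5. Structure of the paper

Section 2 recalls fixed point Floer cohomology and defines the factor attached to $L$. The key step is Lemma 3.1.2. It produces a class $\theta\in HF(\tau_L^2)$ such that $[L]\,\theta^j\neq0$ for all $j$ up to any given bound. The reason is that a Dehn twist acts by $-1$ on this product and by $+1$ on every class that could cancel it. Theorems A–D follow in Sections 3.2–3.5. The local Floer-theoretic input is proved in Section 3.6.

## 2. Preliminaries

### 2.1. Fixed point Floer cohomology

We work over the algebraically closed field
$$\Lambda=\Big\{\sum a_iT^{\lambda_i}: a_i\in\mathbb C,\ \lambda_i\to+\infty\Big\}.$$
Its valuation ring is $\Lambda_0$, with maximal ideal $\Lambda_+$. Put $A=QH(X)=H^*(X;\Lambda)$ and $\langle a\rangle=\int_Xa$. The algebra $A$ is supercommutative and $\mathbb Z/2N$-graded. The pairing $\langle ab\rangle=\int_Xa\cup b$ is non-degenerate.

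We use the following standard properties of Floer cohomology on strongly semi-positive manifolds [PSS96, Sei97, Sei08, MS12, Ton15].

- **(F1)** Each symplectomorphism $\psi$ has a finite-dimensional $\mathbb Z/2$-graded group $HF(\psi)$, whose Euler characteristic is the Lefschetz number of $\psi$. There are associative unital products $HF(\psi)\otimes HF(\psi')\to HF(\psi\psi')$, and $HF(\mathrm{id})=A$ as a ring.
- **(F2)** If $\psi$ acts trivially on $H^*(X)$, then the left and right actions of $A$ on $HF(\psi)$ agree up to the Koszul sign.
- **(F3)** The pairing $(v,v')\mapsto\langle vv'\rangle$ between $HF(\psi)$ and $HF(\psi^{-1})$ is perfect.
- **(F4)** Hamiltonian diffeomorphisms are Floer-trivial.
- **(F5)** A symplectomorphism $\tau$ commuting with $\psi$ acts on $\bigoplus_jHF(\psi^j)$ by a ring automorphism, which is $\tau^*$ on $A$. The action is given by pulling back the Floer data and then applying a continuation map.

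Our convention is that the Floer complex of a $C^2$-small autonomous Hamiltonian is its Morse cochain complex, with the differential increasing the function.

### 2.2. Dehn twists

Fix a parametrization of $L$ and a Weinstein neighborhood $\{|p|\leq3r\}\subset T^*S^n$. Away from $L$, the function $|p|$ generates the normalized geodesic flow, which has period $2\pi$. Put
$$U=\{|p|\leq r\},\qquad Y=X\setminus\{|p|<2r\}.$$

Choose $g_0$ with $g_0'=-\pi$ near $0$ and $g_0=0$ on $[r/2,\infty)$. The time-one map of $g_0(|p|)$ extends over $L$ by the antipodal map. This extension $\tau$ is $\tau_L$ or $\tau_L^{-1}$, depending on conventions. By (F3), the difference does not affect our statements.

Next choose a smooth function $g$ with
$$g'=-2\pi \text{ on }[0,r],\qquad g''>0\text{ on }(r,2r),\qquad g=0\text{ on }[2r,\infty).$$
Let $\phi$ be the time-one map of $g(|p|)$, extended by the identity. It has three properties.

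- It is Hamiltonian isotopic to $\tau^2$, because $(g-2g_0)(|p|)$ is smooth on $X$.
- It commutes with $\tau$, because their supports are disjoint.
- For $j\geq1$, the components of $\mathrm{Fix}(\phi^j)$ are $U$, $Y$, and $j-1$ sphere bundles $\{|p|=\mathrm{const}\}$ between them.

We write $V_j=HF(\phi^j)$, and denote by $\iota$ the action of $\tau$ on $\bigoplus_jV_j$. The maps $\tau$ and $\phi$ have unique gradings modulo $2N$ that are trivial on $Y$ [Sei00]. Thus $\bigoplus_j V_j$ is $\mathbb Z/2N$-graded, and $\iota$ preserves degrees.

From now on $x=[L]\in H^n(X)$, so that $\langle x^2\rangle=\pm2$. By the Picard–Lefschetz formula, $\tau^*$ is the reflection in $x$. In particular $\phi^*=\mathrm{id}$, so even elements of $A$ are central in $\bigoplus_jV_j$.

Since $x|_L\neq0$, the restriction $H^*(X)\to H^*(U)$ is onto. The Gysin map $H^*(L)\to H^{*+n}(X)$ is injective, so $H^*(X)\to H^*(Y)$ is also onto. Its kernel is spanned by $x$ and the point class.

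### 2.3. The factor attached to a Lagrangian sphere

The reflection $\tau^*$ is a ring automorphism of $A$, and its $(-1)$-eigenspace is $\Lambda x$. Hence $x$ times an invariant element is a multiple of $x$. This gives
$$xA=\Lambda x\oplus\Lambda x^2,\qquad x^3=4\beta x\quad\text{for some }\beta\in\Lambda. \tag{2.3.1}$$
The second identity is the cubic equation of [BM16]. Define an idempotent $e$ as follows.

- If $\beta\neq0$, then $xA=\Lambda e_+\oplus\Lambda e_-$, where
$$e_\pm=\pm\frac{x}{4\sqrt\beta}+\frac{x^2}{8\beta}$$
are the idempotents used in [Kaw23]. Put $e=e_++e_-$.
- If $\beta=0$, then $A/\mathrm{Ann}(x)\cong\Lambda[x]/(x^2)$ is local. So exactly one primitive idempotent of $A$ does not annihilate $x$. Call it $e$.

In both cases $e$ is the smallest idempotent with $ex=x$. The grading automorphisms preserve $\Lambda x$, so they fix $e$, and $e$ has degree zero.

If $\beta=0$, then $eA$ is a local Frobenius algebra. Its socle is one-dimensional and lies in every non-zero ideal. By (2.3.1), the maximal ideal annihilates $x^2$, so the socle is $\Lambda x^2$. Therefore, for either value of $\beta$,
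$$\text{every non-zero ideal of }eA\text{ meets }xA\text{ non-trivially.} \tag{2.3.2}$$

## 3. Proofs

### 3.1. Floer cohomology of the iterates

For a complex $C$ over $\Lambda_0$, write $\overline C=C/\Lambda_+C$.

**Proposition 3.1.1.** *Fix $J\geq1$. For $1\leq j\leq J$ there are finitely generated free $\mathbb Z/2N$-graded complexes $C_j$ over $\Lambda_0$ with $H(C_j\otimes\Lambda)=V_j$. The automorphism $\iota$, the products $V_j\otimes V_1\to V_{j+1}$ for $j<J$, and the action of each $a\in H^*(X;\mathbb C)$ on $V_1$ are induced by chain maps over $\Lambda_0$. Their reductions satisfy the following.*

- **(a)** *There is a decomposition*
$$H(\overline C_j)=H^*(U)\,\theta_j\oplus Z_j\oplus H^*(Y)\,\sigma_j,$$
*where $Z_1=0$, and $\theta_j,\sigma_j$ are symbols of degrees $j(2n-2)$ and $0$.*
- **(b)** *A class $a$ acts on $H(\overline C_1)$ by cup product with $a|_U$ and $a|_Y$.*
- **(c)** *If two classes have $U$-components $a\theta_j$ and $a'\theta_1$, then their product has $U$-component $(a\cup a')\theta_{j+1}$.*
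- **(d)** *The map $\iota$ acts as $\tau^*$ on $H^*(U)$, and as the identity on the other two summands.*

We postpone the proof to Section 3.6 and first derive the key lemma.

**Lemma 3.1.2.** *Fix $J\geq1$. There are classes $\sigma,\theta\in V_1$, of degrees $0$ and $2n-2$, with the following properties.*

1. *We have $\dim V_1=\dim A$ and $\mathrm{Ann}(\sigma)=xA$. The classes $\theta,x\theta$ form a basis of $V_1/A\sigma$.*
2. *We have $x\theta^j\neq0$ for $1\leq j\leq J$.*
3. *If $x^2\theta\neq0$, then $x\theta$ and $x^2\theta$ are linearly independent.*

*Proof.* After splitting off contractible summands and transferring the chain maps, we may assume that each $\overline C_j$ has zero differential.

By (d), the reduction of $\iota$ is diagonalizable with eigenvalues $\pm1$. Its $(-1)$-eigenspace is the line spanned by $(x|_U)\theta_j$. Apply Hensel's lemma to the characteristic polynomial of $\iota$. This gives a graded splitting
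$$C_j=C_j^+\oplus C_j^-,$$
where the eigenvalues of $\iota$ on $C_j^\pm$ are congruent to $\pm1$ modulo $\Lambda_+$. The differential commutes with $\iota$, so it preserves both summands. It vanishes on $C_j^-$, since that summand has rank one.

By $(*)$ and Poincaré duality, $H^*(X)$ vanishes in degrees congruent to $1$ or $2n-1$ modulo $2N$. The same holds for its quotient $H^*(Y)$. The summand $H^*(U)\theta_1$ lies in even degrees. Thus $C_1$ is zero in degrees $1$ and $2n-1$.

Choose homogeneous lifts $\sigma,\theta\in C_1^+$ of $\sigma_1,\theta_1$. They are cycles for degree reasons. By (b) and the surjectivity of the two restriction maps, the cycles $a\sigma$ and $a\theta$, for $a\in H^*(X;\mathbb C)$, span $\overline C_1$. By Nakayama's lemma they span $C_1$. Hence $C_1$ has zero differential, and
$$\dim V_1=\dim H^*(U)+\dim H^*(Y)=\dim A .$$

Since $\iota(xv)=-x\,\iota(v)$, multiplication by $x$ maps $C_1^\pm$ to $C_1^\mp$. In particular $x\theta\in C_1^-$ and $x^2\theta\in C_1^+$, which proves item 3 once $x\theta\neq0$.

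The reduction of $x\theta$ is non-zero, so $x\theta$ generates $C_1^-$. The reduction of $x\sigma$ is zero, because $x|_Y=0$. Hence $x\sigma=c\,x\theta$ for some $c\in\Lambda_+$. Replace $\sigma$ by $\sigma-c\theta$. This changes neither its reduction nor its degree, and now $x\sigma=0$.

The reductions of the classes $a\sigma$ span $H^*(Y)\sigma_1$, so $\dim A\sigma\geq\dim A-2$. On the other hand, $\mathrm{Ann}(\sigma)$ contains the two-dimensional ideal $xA$. So $\mathrm{Ann}(\sigma)=xA$. The reductions of $\theta$ and $x\theta$ span the complementary summand $H^*(U)\theta_1$. This proves item 1.

Finally, multiply $x\theta$ by $\theta$ a further $j-1$ times at chain level. By (c), the result is a cycle in $C_j$ whose reduction has $U$-component $(x|_U)\theta_j$. Its projection to $C_j^-$ is therefore non-zero. As $C_j^-$ is a direct summand with zero differential, this cycle is non-zero in $V_j$. This proves item 2. ∎

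### 3.2. Proof of Theorem A

Odd powers of $\tau$ have Lefschetz number $\chi(X)-2$, so they are not Floer-trivial. Thus condition 1 says that $\phi^m$ is Floer-trivial for some $m\geq1$, and condition 2 says that $\phi$ is Floer-trivial. Clearly 2 implies 1.

If $\beta\neq0$, then $x^3\theta=4\beta x\theta\neq0$, so condition 3 holds. This gives the last assertion of the theorem.

*Condition 1 implies condition 3.* We may assume that $\beta=0$. Let $u\in V_m$ be even and invertible, and apply Lemma 3.1.2 with $J=2m$. The element $w=u^{-1}\theta^m\in A$ is even, hence central. So
$$u^2\,xw^2=x\theta^{2m}\neq0 .$$
By (2.3.1) we can write $xw=\alpha x+\alpha'x^2$. Since $x^3=0$, we get
$$x^2w=\alpha x^2,\qquad xw^2=\alpha^2x+2\alpha\alpha'x^2 .$$
It follows that $\alpha\neq0$. Therefore $x^2\theta^m=\alpha\,ux^2\neq0$, and in particular $x^2\theta\neq0$.

*Condition 3 implies condition 2.* We have $V_1=A\sigma+A\theta$ and $x^2\sigma=0$, so condition 3 means that $x^2\theta\neq0$. Put
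$$v=(1-e)\sigma+e\theta .$$
We claim that $\mathrm{Ann}(v)=0$.

- The ideal $\mathrm{Ann}(\sigma)=xA$ lies in $eA$. So no non-zero element of $(1-e)A$ annihilates $v$.
- By Lemma 3.1.2(3), the ideal $\mathrm{Ann}(\theta)\cap eA$ meets $xA$ trivially. By (2.3.2), it is zero.

This proves the claim. Since $\dim V_1=\dim A$, we conclude that
$$V_1\text{ is a free }A\text{-module with basis }v. \tag{3.2.1}$$

By (F3), the even functional $av\mapsto\langle a\rangle$ on $V_1$ is given by pairing with an even class $v'\in V_{-1}$. Thus $\langle avv'\rangle=\langle a\rangle$ for all $a\in A$, which means that $vv'=1$. The element $v'v\in A$ is central, so
$$1=v(v'v)v'=(v'v)(vv')=v'v .$$
Hence $\phi$ is Floer-trivial. ∎

### 3.3. Proof of Theorem B

Suppose first that $\beta\neq0$. Then $eA=\Lambda[x]/(x^2-4\beta)\cong\mathcal M(D_2)$. Comparing degrees in (2.3.1) gives $n\equiv0\pmod N$, which is (1.3.1) for $\mu=2$.

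Now suppose that $\beta=0$. By Theorem A, statement (3.2.1) holds. So $eV_1$ is free over $eA$ with basis $e\theta$, and there is a unique $y\in eA$ with
$$e\sigma=y\theta .$$
This element is homogeneous of degree $2-2n$. Since $x\sigma=0$, we have $xy=0$. In particular $y$ is not a unit of the local ring $eA$, so it is nilpotent.

By (3.2.1), $(1-e)V_1=(1-e)A\sigma$. Hence $eA/yA\cong V_1/A\sigma$. By Lemma 3.1.2(1), this quotient has basis $e,x$, so
$$eA=\Lambda e\oplus\Lambda x\oplus yA .$$
Let $\Lambda[y]\subset eA$ be the subalgebra generated by $y$. Substituting the last identity into itself, and using that $y$ is nilpotent and $xy=0$, we obtain
$$eA=\Lambda[y]\oplus\Lambda x,\qquad yA=y\Lambda[y].$$

Write $x^2=\alpha e+\alpha'x+ya$. Multiplying by $x$ gives $0=\alpha x+\alpha'x^2$, so $\alpha=\alpha'=0$. Thus $x^2$ is a non-zero element of $y\Lambda[y]$ that is annihilated by $y$. It follows that
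$$x^2=c\,y^l,\qquad c\neq0,$$
where $l\geq1$ is the largest integer with $y^l\neq0$.

The algebra $eA$ therefore has basis $e,y,\dots,y^l,x$, with relations $xy=0$ and $x^2=cy^l$. After rescaling $y$, it is $\mathcal M(D_\mu)$ with $\mu=l+2$. Comparing degrees in the second relation gives $2n\equiv l(2-2n)\pmod{2N}$, which is (1.3.1). ∎

### 3.4. Proof of Theorem C

Suppose that $\tau_L$ has finite order, so that Theorem B applies. Then (1.3.1) shows that $n-1$ is invertible modulo $N$. Moreover,
$$QH(X)/([L])\cong\Lambda[y]/(y^{\mu-2})\oplus QH'$$
is Frobenius. This proves items 1 and 2.

For item 3 we use the following lemma. Its first alternative is Kawamoto's argument with shared idempotents [Kaw23].

**Lemma 3.4.1.** *Suppose that $\tau_L$ has finite Floer order. Let $S\ni x$ be a set of classes of Lagrangian spheres, connected under the relation of having non-zero intersection number. Then $S$ lies in a root system of type $A$, or the intersection form has rank at most two on the span of $S$.*

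*Proof.* Suppose that $x',x''\in S$ have non-zero intersection number. Then $x'x''$ is a non-zero element of $x'A\cap x''A$. By Section 2.3, each of these two ideals is either reduced or nilpotent, so they are of the same kind. Hence either all classes in $S$ are nilpotent, or none is.

*Case $\beta\neq0$.* We have $x=2\sqrt\beta\,(e_+-e_-)$. From $\langle x\rangle=0$ and $\langle x^2\rangle=2\epsilon$, with $\epsilon=(-1)^{n/2}$, we get $\langle e_\pm\rangle=\epsilon/(4\beta)$. The same formulas hold for each class in $S$.

Two classes with non-zero product share an idempotent, and therefore have the same $\beta$. So every class in $S$ has the form $2\sqrt\beta\,(e_i-e_k)$, where the $e_i$ are orthogonal idempotents with equal traces. These differences form a root system of type $A$.

*Case $\beta=0$.* Two classes with non-zero product lie in the same local factor. So $S$ lies in the maximal ideal $\mathfrak m$ of $eA$. By Theorem B, $\dim\mathfrak m/\mathfrak m^2\leq2$.

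For $x'\in S$, the reflection $s'$ in $x'$ is a non-trivial involution of the local algebra $eA$. In characteristic zero it must act non-trivially on $\mathfrak m/\mathfrak m^2$. Since $s'-\mathrm{id}$ has image $\Lambda x'$, this forces $x'\notin\mathfrak m^2$.

If $a\in\mathfrak m^2$, then $s'(a)-a=\pm\langle ax'\rangle x'$ lies in $\mathfrak m^2$, so $\langle ax'\rangle=0$. Thus the intersection form on the span of $S$ factors through its image in $\mathfrak m/\mathfrak m^2$. ∎

Let $X$ be as in item 3, and let $\Delta$ be the set of classes of vanishing cycles of its nodal degenerations. These classes are represented by Lagrangian spheres. We use the following classical facts [Del80, Section 4.4; Bea86].

- The set $\Delta$ is connected in the sense of Lemma 3.4.1.
- It spans the primitive middle cohomology, on which the intersection form is non-degenerate of rank at least five.
- It is infinite, except for the cubic surface, where it is the root system $E_6$, and for the intersection of two quadrics, where it is $D_{n+3}$.

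The class $x$ is non-zero, and it is primitive because $L$ is Lagrangian. So it has non-zero intersection number with some element of $\Delta$. The set $S=\Delta\cup\{x\}$ then violates both alternatives of Lemma 3.4.1. This proves item 3. ∎

### 3.5. Proof of Theorem D: from symplectic to algebraic geometry

The Fubini–Study form on $X$ is monotone, so $(*)$ holds. Symplectic parallel transport defines a homomorphism
$$\pi_1(\check{\mathbb P}^M\setminus V^\vee)\longrightarrow\pi_0\mathrm{Symp}(X),$$
which takes a meridian to the Dehn twist about a vanishing cycle [Ton15, Sections 1 and 3]. The first assertion now follows from Theorem B.

For each of the three listed varieties, $V^\vee$ is a quartic hypersurface, and its complement is a single orbit of a complex semi-simple group [LM01]. Such an orbit has finite fundamental group. The Lefschetz hyperplane theorem and Poincaré duality show that $X$ has no odd cohomology.

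The pairs $(n,N)$ are $(8,5)$, $(14,9)$ and $(26,17)$. In each case $2(n-1)\equiv-1\pmod N$, so (1.3.1) gives $\mu\equiv3\pmod N$. In particular $\mu\neq2$, and the class of the vanishing cycle is nilpotent. ∎

### 3.6. Proof of Proposition 3.1.1

We use local Floer cohomology, which goes back to Floer [Flo89] and Poźniak [Poz99] and was applied to Dehn twists by Seidel [Sei97]. See [JYZ] for computations with iterated twists in Liouville domains.

*Step 1: Solutions of small energy are local.* The differentials and the finitely many maps in the proposition count sections of flat $X$-bundles over cylinders and pairs of pants. The monodromies are powers of $\phi$. Fix almost complex structures for these bundles. Choose regular data by perturbing them, and adding Hamiltonian terms, by an amount at most $\delta$ in $C^\infty$.

For each component $K$ of $\mathrm{Fix}(\phi^j)$, choose a small neighborhood $\mathcal N(K)$ of the constant paths at $K$ in the $\phi^j$-twisted loop space. Choose these neighborhoods with disjoint closures. For small $\delta$, all generators lie in them.

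Call a solution *local* if it has the following two properties.

- On each cylindrical part of the domain, all its loops lie in a single $\mathcal N(K)$.
- On a pair of pants, the remaining compact part maps into a small ball about a common fixed point of the monodromies.

There is $\hbar>0$ such that, for all small $\delta$, every solution of energy less than $\hbar$ is local. Indeed, consider a sequence of solutions for which $\delta$ and the energy tend to zero. By the mean value inequality, their derivatives tend to zero uniformly. So every loop is eventually close to a constant path at a fixed point, and each cylindrical part is connected.

In the product $V_j\otimes V_1\to V_{j+1}$, the common fixed point lies in $\mathrm{Fix}(\phi)=U\sqcup Y$. Hence a local solution has all three ends near $U$, or all three ends near $Y$.

*Step 2: The complexes $C_j$.* The action one-form is closed and vanishes along the constant paths at $K$. It therefore has a primitive on $\mathcal N(K)$ that vanishes on $K$. Use this primitive, together with the Hamiltonian term, to define the action of each generator. These actions tend to zero with $\delta$.

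Rescale each generator by the power of $T$ corresponding to its action, and let $C_j$ be the $\Lambda_0$-span of the rescaled generators. By Stokes' theorem, local solutions now have weight $T^0$. Every other solution has weight $T^\lambda$ with $\lambda\geq\hbar-o(1)>0$.

Thus all our maps are defined over $\Lambda_0$, and their reductions count exactly the local solutions. In particular, $\overline C_j$ is the direct sum of the local Floer complexes of the components of $\mathrm{Fix}(\phi^j)$. Let $Z_j$ be the local cohomology of the $j-1$ sphere bundles.

The map $\tau$ is the identity near every component other than $U$. There $\iota$ is a local continuation map, so it acts as the identity on local cohomology.

*Step 3: The components $U$ and $Y$.* Let $K\in\{U,Y\}$. Near $K$, the map $\phi$ is the time-one map of a non-negative function that vanishes exactly on $K$, and to infinite order along $\partial K$. This function is $g(|p|)$ for $K=Y$, and $g(|p|)+2\pi|p|-\mathrm{const}$ for $K=U$.

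Cutting off its radial derivative close to $K$ gives a $\tau$-invariant function $G_K$ on $X$. It agrees with the given function near $K$, equals a constant $c>0$ away from a thin collar, and has no critical values in $(0,c)$. By the infinite order of vanishing, we can make $JG_K$ as $C^2$-small as we like.

Shrink the neighborhoods in Step 1 if necessary. The local solutions at $K$ are then the same for $\phi^j$ and for the time-one map of $jG_K$.

For the latter map, the zero-area part of Floer theory is the Morse theory of $jG_K$ [SZ92]. The PSS map identifies its cohomology with $H^*(X)$, compatibly with products, cap products and the action of $\tau$ [PSS96]. These operations respect the action filtration, up to errors that tend to zero with $\delta$.

The local complex at $K$ is the quotient by the generators on the level $\{G_K=c\}$. Hence its cohomology is $H^*(K)$, and the quotient map induces the restriction $H^*(X)\to H^*(K)$. This restriction is onto by Section 2.2. So the local products are cup products, a class $a$ acts through $a|_K$, and $\iota$ acts as $\tau^*$. This proves (b), (c) and (d).

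*Step 4: Degrees.* On $X\setminus L$, the grading of $\phi^j$ is obtained by following the flow of $jg(|p|)$. Near $Y$ this is the flow of $jG_Y$, so there is no degree shift.

Near $\partial U$ it is the flow of $jG_U$, composed with the normalized geodesic flow run backwards for $j$ periods. One period of the geodesic flow is a loop of Maslov index $n-1$, generated by the positive Hamiltonian $2\pi|p|$. In our convention, composing with this loop lowers degrees by $2(n-1)$; compare [Sei00, Section 5]. The summand $H^*(U)$ is therefore shifted up by $j(2n-2)$. This proves (a). ∎
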